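\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,times}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cG}{\mathcal{G}}
\allowdisplaybreaks

\begin{document}
\title{\Large\bf A sharp boundary estimate in conformally invariant equations:\\ two problems of Brezis and Merle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a smooth bounded planar domain $\Omega$, Brezis and Merle asked whether their interior estimates for
$$-\Delta u=K(x)e^{2u}\quad\mathrm{in}\;\Omega,\qquad u=0\quad\mathrm{on}\;\partial\Omega$$
hold up to the boundary along uniformly convergent sequences of coefficients. We prove that a modulus of continuity $\omega$ for $K$ yields such an estimate if and only if $\omega(t)=o(\sqrt t)$. No bound on the volume is needed when $K$ is bounded away from zero. Both of their questions have a negative answer, even for one fixed positive $K\in C^{1/2}(\overline\Omega)$. The same results hold for the Q-curvature equation with Navier boundary conditions in every even dimension.
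\end{abstract}

\section{Introduction}
In 1991, Brezis and Merle \cite{BM} studied the Dirichlet problem
\begin{equation}\label{equ:2d}
-\Delta u=K(x)e^{2u}\quad\mathrm{in}\;\Omega\subset\mr^2,\qquad u=0\quad\mathrm{on}\;\partial\Omega
\end{equation}
with rough coefficients. (Their unknown and coefficient are $2u$ and $2K$.) Throughout this paper, $\Omega$ is a bounded domain with smooth boundary. They obtained the following interior estimate.

\begin{theorem}\label{thm:BM}(Brezis--Merle \cite{BM})
Suppose $u_k$ solves \eqref{equ:2d} with coefficient $K_k$, and all the pairs $(K_k,u_k)$ satisfy, with fixed constants, one of the conditions
$$\mathrm{(i)}\quad 0\leq K\leq b,\;\;\int_\Omega e^{2u}\ud x\leq\Lambda;\qquad\qquad\mathrm{(ii)}\quad 0<a\leq K\leq b.$$
Then $u_k$ is bounded in $L^\infty_{loc}(\Omega)$.
\end{theorem}

They showed by an example that (i) allows blow-up at the boundary, and they posed two questions (Open Problems 1 and 2 in \cite{BM}). Is $u_k$ bounded in $L^\infty(\Omega)$ if (i) holds and $K_k$ converges in $C(\overline\Omega)$? Is it bounded if (ii) holds, at least when $K_k$ converges in $C(\overline\Omega)$?

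Our main theorem answers both questions and determines exactly how much continuity is needed. By a \emph{modulus} we mean a continuous, concave, non-decreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. We write $[K]_\omega=\sup_{x\neq y}|K(x)-K(y)|/\omega(|x-y|)$.

\begin{theorem}\label{thm:main}
Let $\omega$ be a modulus.
\begin{enumerate}
\item[(1)] Suppose $\omega(t)/\sqrt t\to0$ as $t\to0$. If $[K]_\omega\leq b$ and (i) or (ii) holds, then a solution of \eqref{equ:2d} satisfies $0\leq u\leq C$ in $\Omega$, where $C$ depends only on $\Omega$, $\omega$ and the constants in (i) or (ii).
\item[(2)] Suppose $\limsup_{t\to0}\omega(t)/\sqrt t>0$. Then there is a positive function $K$ on $\overline\Omega$ with $[K]_\omega<\infty$ for which \eqref{equ:2d} has two sequences of solutions $u_k$ and $\hat u_k$ with
$$\max_\Omega u_k\to\infty,\qquad\sup_k\int_\Omega e^{2u_k}\ud x<\infty,\qquad\int_\Omega e^{2\hat u_k}\ud x\to\infty.$$
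\end{enumerate}
\end{theorem}
In particular, the estimate holds for bounded subsets of $C^s(\overline\Omega)$ if and only if $s>1/2$.

The interior questions raised in \cite{BM} led to the quantization theorem of Li and Shafrir \cite{LS} and to the $\sup+\inf$ inequalities of Shafrir \cite{Sh}, Brezis, Li and Shafrir \cite{BLS}, and Chen and Lin \cite{CLin}. Near the boundary, the usual tool is the method of moving planes, as in de Figueiredo, Lions and Nussbaum \cite{FLN}. Chen and Li \cite{CL} and Ma and Wei \cite{MW} applied it to \eqref{equ:2d}, but it requires control of $\nabla\log K$. The closest results known to us are due to Bahoura, who worked under (i). He treated Lipschitz coefficients in \cite{Ba1}, and coefficients in $C^s$, $s>1/2$, in \cite{Ba2} when the total curvature allows only a few bubbles. Both the exponent $1/2$ and the use of a Pohozaev identity for this problem appear in his work. To our knowledge, neither the estimate without such a restriction nor a counterexample to the two questions was known.

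In higher dimensions $n=2m$, we consider the Q-curvature equation with Navier conditions
\begin{equation}\label{equ:general}
(-\Delta)^mu=K(x)e^{nu}\quad\mathrm{in}\;\Omega\subset\mr^n,\qquad u=\Delta u=\cdots=\Delta^{m-1}u=0\quad\mathrm{on}\;\partial\Omega.
\end{equation}
Here $K\geq 0$ is bounded and measurable, and a solution always belongs to $W^{n,p}(\Omega)$ for all $p<\infty$. For $n=4$, regular coefficients and bounded total curvature, boundary blow-up was excluded by Wei \cite{Wei} and Lin and Wei \cite{LinWei}. See \cite{RW}, \cite{MP} for Dirichlet conditions, which we do not treat.

Part (1) will follow from an estimate that does not even require $K$ to be continuous. Let $d(x)=\mathrm{dist}(x,\partial\Omega)$. We say that $K$ satisfies the boundary oscillation condition $\mathbf{(BOC)}_{\varepsilon,\delta}$, where $\varepsilon>0$ and $0<\delta<1$, if
$$|K(x)-K(y)|\leq\varepsilon\,d(x)\quad\mathrm{whenever}\quad d(x)\leq\delta,\;\;|x-y|\leq d(x)^2.$$

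\begin{theorem}\label{thm:general}
Let $n\geq2$ be even and $0<a\leq b$. There is $\varepsilon_0=\varepsilon_0(\Omega,a,b)>0$ with the following property. If $a\leq K\leq b$ and $K$ satisfies $\mathbf{(BOC)}_{\varepsilon_0,\delta}$, then every solution of \eqref{equ:general} satisfies $0\leq u\leq C(\Omega,a,b,\delta)$.
\end{theorem}

\begin{theorem}\label{thm:higher}
Theorem \ref{thm:main} holds for \eqref{equ:general} in every even dimension $n\geq2$, with $e^{nu}$ in place of $e^{2u}$. In part (2), $K$ can be chosen arbitrarily close in $C(\overline\Omega)$ to any positive Lipschitz function for which \eqref{equ:general} is solvable.
\end{theorem}

\begin{remark}
At the exponent $1/2$ the size of the seminorm matters, since $|K(x)-K(y)|\leq\varepsilon_0|x-y|^{1/2}$ implies $\mathbf{(BOC)}_{\varepsilon_0,\delta}$. The threshold has a simple heuristic explanation. A bubble at distance $d$ from the boundary has width of order $d^2$. The boundary repels it with a force of order $1/d$, while $K$ exerts a force of order at most $\omega(d^2)/d^2$.
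\end{remark}

Our method comes from the Liouville-type theorem of M. Li \cite{Li}. There, one bound for the total curvature follows from the integral representation and Jensen's inequality. The opposite bound follows from a Pohozaev identity obtained, after Xu \cite{Xu}, by symmetrizing the logarithmic kernel. In Lemma \ref{lem:sup} we make the same comparison quantitative on finite balls, and deduce that no bubble is narrower than $cd^2$. A second Pohozaev identity then balances the two forces for all bubbles at once, so that their number plays no role.

\section{Crucial Lemmas}
Set $\gamma_n=(n-1)!|\mathbb S^n|/2\geq2\pi$, so that $(-\Delta)^m\log\frac1{|x|}=\gamma_n\delta_0$. Let $\cG$ be the $m$-th power of the inverse of the Dirichlet Laplacian $-\Delta$, and let $G(x,y)=G(y,x)\geq0$ be its kernel. The solutions of \eqref{equ:general} are exactly the functions $u\in C(\overline\Omega)$ with $u=\cG(Ke^{nu})$. By Lemma \ref{lem:Green}, with $D=\mathrm{diam}\,\Omega$ and some $c_0=c_0(n)\in(0,1/2]$,
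\begin{equation}\label{G1}
\log^+\frac{c_0d(x)}{|x-y|}\leq\gamma_nG(x,y)\leq\log\frac{D}{c_0|x-y|},
\end{equation}
\begin{equation}\label{G2}
G(x,y)\leq\frac{Cd(y)}{|x-y|},\qquad|\nabla_xG(x,y)|\leq\frac{C}{|x-y|}.
\end{equation}
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $\Omega,a,b$. In particular, they do not depend on $\delta$.

Let $\nu$ be the outer normal and $\Omega_t=\{x\in\Omega:d(x)<t\}$. Fix $t_0\in(0,1/4)$ so small that $t_0\nu$ is $1$-Lipschitz and that $(\xi,t)\mapsto\xi-t\nu(\xi)$ is a diffeomorphism from $\partial\Omega\times[0,t_0]$ onto $\overline{\Omega_{t_0}}$, with inverse $x\mapsto(\pi(x),d(x))$.

Given a solution $u$, we put $f=Ke^{nu}$, extended by zero outside $\Omega$, and
$$v_j=(-\Delta)^ju,\qquad\bar v_j(x)=\fint_{B_{d(x)}(x)}v_j\ud y,\qquad\bar u=\bar v_0,\qquad M(x)=\int_{B_{3d(x)/4}(x)}f\ud y.$$
By the maximum principle, $v_0,\dots,v_{m-1}$ are non-negative and superharmonic. Hence their means over concentric balls do not increase with the radius.

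We begin with a local integral representation.

\begin{lemma}\label{lem:rep}
Let $x_0\in\Omega$ and $d=d(x_0)$, and define $h$ by
\begin{equation}\label{rep}
u(x)=\frac1{\gamma_n}\int_{B_{3d/4}(x_0)}\log\frac{d}{|x-y|}f(y)\ud y+h(x).
\end{equation}
Then, for $0\leq j\leq m-1$ and with $C=C(n)$,
$$M(x_0)\leq Cd^{2j}\bar v_j(x_0),\qquad|\Delta^jh|+d|\nabla\Delta^jh|\leq C\bar v_j(x_0)\quad\mathrm{in}\;B_{d/2}(x_0).$$
\end{lemma}
\begin{proof}
We use only $v_j\geq0$ and $v_m=f\geq 0$, so by scaling we may take $x_0=0$ and $d=1$. Choose $0\leq\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Then
$$M(0)\leq\int\eta f\ud x=\int v_j(-\Delta)^{m-j}\eta\ud x\leq C\bar v_j(0).$$
The function $\Delta^jh$ is polyharmonic in $B_{3/4}$. Since $\Delta^j\log|x|$ is locally integrable, its norm in $L^1(B_{3/4})$ is at most $C(\bar v_j(0)+M(0))$. The interior estimates for polyharmonic functions finish the proof.
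\end{proof}

The next two lemmas adapt arguments of \cite{BM} to \eqref{equ:general}.

\begin{lemma}\label{lem:Jensen}
Let $0\leq K\leq b$, $z\in\Omega$, $0<r\leq1$ and $0<\theta<1$. Suppose that $\int_{B_r(z)}f\ud y\leq\theta\gamma_n$ and
\begin{equation}\label{upper}
u(x)\leq\frac1{\gamma_n}\int_{B_r(z)}\log\frac{2r}{|x-y|}f(y)\ud y+A\quad\mathrm{in}\;\Omega\cap B_{r/2}(z).
\end{equation}
Then $u\leq C(n,b,\theta,A)$ in $\Omega\cap B_{r/4}(z)$. Moreover, \eqref{upper} always holds with $A$ depending only on $\Omega$, $r$ and an upper bound for $\int_\Omega f\ud y$.
\end{lemma}
\begin{proof}
We may assume $\int_{B_r(z)}f\ud y>0$. Let $\mu$ be the probability measure on $B_r(z)$ proportional to $f\ud y$, and let $p=\theta^{-1/2}>1$. The logarithm in \eqref{upper} is non-negative, so Jensen's inequality gives
$$e^{npu(x)}\leq e^{npA}\int\Big(\frac{2r}{|x-y|}\Big)^{n\sqrt\theta}\ud\mu(y)\quad\mathrm{in}\;\Omega\cap B_{r/2}(z).$$
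Thus $\int_{B_{r/2}(z)}f^p\ud x\leq Cr^n$. Now let $x\in\Omega\cap B_{r/4}(z)$. By H\"older's inequality, the ball $B_{r/2}(z)$ contributes at most $Cr^n$ to the first term in \eqref{upper}. The rest of $B_r(z)$ contributes at most $\log8$. The last assertion follows from the upper bound in \eqref{G1}.
\end{proof}

\begin{lemma}\label{lem:interior}
Let $a\leq K\leq b$ and $\tau>0$. On $\Omega\setminus\Omega_\tau$, the solution $u$ and its derivatives up to order $n-1$ are bounded by a constant $C_\tau=C(\Omega,a,b,\tau)$.
\end{lemma}
\begin{proof}
Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $-\Delta$, with eigenvalue $\lambda_1$. Then $\int f\varphi_1=\lambda_1^m\int u\varphi_1$ and $f\geq ae^{nu}\geq2\lambda_1^mu-C$. Hence $\int e^{nu}\varphi_1\leq C$, and so $\int_{\Omega\setminus\Omega_{\tau/2}}e^{nu}\ud x\leq\Lambda_\tau$ for some $\Lambda_\tau=\Lambda(\Omega,a,b,\tau)$.

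Put $s=c_0\tau/4$. Choose $r<\min\{s,1\}$ so small and $\theta<1$ so close to $1$ that
$$\int_{r<|x|<s}(s/|x|)^{n\theta}\ud x>\Lambda_\tau.$$
Let $d(z)\geq\tau$. If $\int_{B_r(z)}f\ud y\geq\theta\gamma_n$, the lower bound in \eqref{G1} gives $u(x)\geq\theta\log\frac{s}{|x-z|}$ for $r<|x-z|<s$, which contradicts the choice of $r$ and $\theta$. So $\int_{B_r(z)}f\ud y\leq\theta\gamma_n$.

Since $\bar u(z)\leq\fint_{B_{d(z)/2}(z)}u\ud y\leq C_\tau$, Lemma \ref{lem:rep} gives \eqref{upper} with $A=C_\tau$. Lemma \ref{lem:Jensen} then yields $u(z)\leq C_\tau$. As $\tau$ is arbitrary, interior elliptic estimates give the bounds for the derivatives.
\end{proof}

The following lemma is the central step. It is an inequality of $\sup+\inf$ type, and for $n=2$ and H\"older continuous $K$ it can also be deduced from \cite{CLin}. Our proof localizes the argument of \cite{Li}. That the cut-off term has a favorable sign was observed by Li and Wei \cite{LW}.

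\begin{lemma}\label{lem:sup}
There is $\delta_1=\delta_1(\Omega,a,b)\in(0,t_0]$ with the following property. If $a\leq K\leq b$ and $K$ satisfies $\mathbf{(BOC)}_{1,\delta}$ with $\delta\leq\delta_1$, then
$$e^{u(x)}\leq Cd(x)^{-2}\quad\mathrm{in}\;\Omega_{\delta/3}.$$
\end{lemma}
\begin{proof}
Fix $x_1\in\Omega_{\delta/3}$ and put $d_1=d(x_1)$. Let $x_0$ maximize $(d_1/2-|x-x_1|)^2e^{u(x)}$ on $\overline{B_{d_1/2}(x_1)}$, and set
$$s=d_1/2-|x_0-x_1|,\quad d=d(x_0),\quad\lambda=e^{-u(x_0)},\quad L=\frac d\lambda,\quad A=\log\frac{d^2}{\lambda}.$$
Then $s\leq d\leq\delta/2$ and $d_1^2e^{u(x_1)}\leq4s^2/\lambda\leq4e^A$. So we may assume $\lambda\leq s^2$, and it suffices to prove $A\leq C$. Note that $A\geq0$ and $\log L=A+|\log d|$. Below, $d$ is as small as we need, by the choice of $\delta_1$.

For $|y|<L$ and $r\leq L$, define
$$w(y)=u(x_0+\lambda y)+\log\lambda,\quad\tilde K(y)=K(x_0+\lambda y),\quad g=\tilde Ke^{nw},\quad\alpha(r)=\frac1{\gamma_n}\int_{B_r}g\ud y.$$
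By the choice of $x_0$, we have $e^u\leq4/\lambda$ in $B_{s/2}(x_0)$. Since $s/\lambda\geq1/s\geq1/d$, it follows that
\begin{equation}\label{w bound}
w(0)=0,\qquad w\leq\log4\quad\mathrm{in}\;B_{1/(2d)}.
\end{equation}

\emph{Step 1: upper bounds for the total curvature.} The lower bound in \eqref{G1} gives
\begin{equation}\label{alpha upper}
\int_0^{c_0L}\alpha(r)\frac{\ud r}{r}=\frac1{\gamma_n}\int_{B_{c_0L}}\log\frac{c_0L}{|y|}\,g(y)\ud y\leq u(x_0)=2\log L-A.
\end{equation}
In particular $\alpha(\sqrt L)\log(c_0\sqrt L)\leq2\log L$. As $L\geq1/d$ is large, we get
\begin{equation}\label{alpha 5}
\alpha(d^{-1/2})\leq\alpha(\sqrt L)\leq5.
\end{equation}
By superharmonicity, Jensen's inequality and Lemma \ref{lem:rep},
$$e^{n\bar u(x_0)}\leq\fint_{B_{3d/4}(x_0)}e^{nu}\ud x\leq Cd^{-n}M(x_0)\leq Cd^{-n}\bar u(x_0).$$
Therefore
\begin{equation}\label{log bound}
M(x_0)+\bar u(x_0)\leq C|\log d|.
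\end{equation}

\emph{Step 2: a local Pohozaev inequality.} Let $16\leq\rho\leq d^{-1/4}$. We differentiate \eqref{rep} and split the rescaled integral at $|z|=\rho$ and $|z|=d^{-1/2}$. By \eqref{alpha 5}, \eqref{log bound} and Lemma \ref{lem:rep}, for $|y|\leq\rho/2$ we have
\begin{equation}\label{grad w}
\nabla w(y)=-\frac1{\gamma_n}\int_{B_\rho}\frac{y-z}{|y-z|^2}g(z)\ud z+R(y),\qquad|R(y)|\leq\frac{10}\rho+Cd^{1/2}|\log d|\leq\frac C\rho.
\end{equation}
Together with \eqref{w bound} and \eqref{alpha 5}, this shows that $|\nabla w|\leq C$ in $B_{\rho/2}$. Since $w(0)=0$, we get $\alpha(1)\geq c$.

Let $1\leq r\leq\rho/4$ and $|y|\leq2r$. The segment from $x_0$ to $x_0+\lambda y$ has length at most $2rd^2$, and its points $x$ satisfy $d/2\leq d(x)\leq2d\leq\delta$. We cut it into at most $9r$ pieces of length at most $d^2/4$. Then $\mathbf{(BOC)}_{1,\delta}$ gives
\begin{equation}\label{osc}
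|\tilde K(y)-\tilde K(0)|\leq18rd.
\end{equation}

Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\eta(y)=\chi(|y|/r)$ and
$$I=\int\eta(y)\langle y,\nabla w(y)\rangle g(y)\ud y.$$
We replace $\tilde K$ by $\tilde K(0)$, integrate by parts, and change $\tilde K(0)$ back to $\tilde K$. By \eqref{alpha 5} and \eqref{osc}, the total error is at most $Cr^2d\leq Cr/\rho$. Hence
\begin{equation}\label{I upper}
I\leq-\int\Big(\eta+\frac1n\langle y,\nabla\eta\rangle\Big)g\ud y+\frac{Cr}\rho\leq-\int\eta g\ud y+C\big(\alpha(2r)-\alpha(r)\big)+\frac{Cr}{\rho}.
\end{equation}
On the other hand, $\eta$ is radially non-increasing, so
$$\frac{\langle\eta(y)y-\eta(z)z,y-z\rangle}{|y-z|^2}=\frac{\eta(y)+\eta(z)}2+\frac{(\eta(y)-\eta(z))(|y|^2-|z|^2)}{2|y-z|^2}\leq\frac{\eta(y)+\eta(z)}2.$$
Inserting \eqref{grad w} in $I$ and symmetrizing in $y$ and $z$, we obtain
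\begin{equation}\label{I lower}
I\geq-\frac{\alpha(\rho)}2\int\eta g\ud y-\frac{Cr}\rho.
\end{equation}
Put $\beta=(2-\alpha)^+$. Since $\int\eta g\ud y\geq\gamma_n\alpha(1)\geq c$, the inequalities \eqref{I upper} and \eqref{I lower} give
\begin{equation}\label{beta}
\beta(\rho)\leq C\big(\alpha(2r)-\alpha(r)\big)+\frac{Cr}\rho.
\end{equation}

\emph{Step 3: comparison of the two bounds.} We add \eqref{beta} over the radii $r=2^i\rho^{1/4}$, $i\geq0$, that are smaller than $\sqrt\rho$. There are at least $\frac14\log_2\rho$ of them. If $\beta(\rho)>0$, the telescoping sum is at most $\alpha(\rho)-\alpha(\rho^{1/4})\leq\beta(\rho^{1/4})$. So in every case
$$\beta(\rho)\leq\frac{C}{\log\rho}\big(\beta(\rho^{1/4})+\rho^{-1/2}\big),\qquad16\leq\rho\leq d^{-1/4}.$$
As $\beta\leq2$, this gives first $\beta(\rho)\leq C/\log\rho$, and then $\beta(\rho)\leq C/(\log\rho)^2$, for $2\leq\rho\leq d^{-1/4}$. By monotonicity, $\beta(\rho)\leq C/(\log d)^2$ for larger $\rho$. Now \eqref{alpha upper} yields
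$$2\log L-A\geq\int_2^{c_0L}(2-\beta(\rho))\frac{\ud\rho}\rho\geq2\log L-C-\frac{C(A+|\log d|)}{(\log d)^2}.$$
Since $d$ is small, we conclude that $A\leq C$.
\end{proof}

We now control the solution by its means.

\begin{lemma}\label{lem:means}
Under the assumptions of Lemma \ref{lem:sup}, let $x\in\Omega_{\delta/6}$ and $d=d(x)$. Then
\begin{equation}\label{pointwise}
1-e^{-nu(x)}\leq C\bar u(x),\qquad|\nabla u(x)|\leq Cd^{-2}\bar u(x),
\end{equation}
and, for $j,k\geq 0$ with $j+k=m-1$,
\begin{equation}\label{energy}
\fint_{B_{d/2}(x)}|\nabla v_j||\nabla v_k|\ud z\leq C|\log d|\,d^{-2}\bar v_j(x)\bar v_k(x).
\end{equation}
\end{lemma}
\begin{proof}
Let $B=B_{3d/4}(x)$, and write $M,\bar u,\bar v_j$ for their values at $x$. From $f\geq a$ and Lemma \ref{lem:sup},
\begin{equation}\label{f bounds}
M\geq cd^n,\qquad f\leq Cd^{-2n}\quad\mathrm{in}\;B.
\end{equation}

Suppose first that $\bar u\leq c_1$, where $c_1=c_1(n)$ is so small that Lemma \ref{lem:rep} gives $M\leq\gamma_n/2$. Lemma \ref{lem:Jensen} with $r=3d/4$ shows that $f\leq C$ in $B_{d/8}(x)$. Then \eqref{rep} gives
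$$u(x)+d|\nabla u(x)|\leq C(d^n+M+\bar u)\leq C\bar u,$$
which implies \eqref{pointwise}. If $\bar u>c_1$, the first inequality in \eqref{pointwise} is trivial. For the second, we differentiate \eqref{rep} and split the integral at $|x-y|=d^2$. By \eqref{f bounds},
$$|\nabla u(x)|\leq Cd^{-2n}d^{2(n-1)}+CMd^{-2}+C\bar ud^{-1}\leq Cd^{-2}\bar u.$$

To prove \eqref{energy}, we use Lemma \ref{lem:rep} in the form
$$|\nabla v_j(z)|\leq CP_j(z)+C\bar v_j/d\quad\mathrm{in}\;B_{d/2}(x),\qquad P_j(z)=\int_B\frac{f(y)}{|z-y|^{2j+1}}\ud y.$$
The mean of $P_j$ over $B_{d/2}(x)$ is at most $CMd^{-2j-1}\leq C\bar v_j/d$. So only the product $P_jP_k$ remains to be estimated. Since $(2j+1)+(2k+1)=n$,
$$\int_{B_{d/2}(x)}P_jP_k\ud z\leq C\int_B\int_B\log\frac{3d}{|y-y'|}f(y')f(y)\ud y'\ud y.$$
We split the inner integral at $|y-y'|=d^3$. By \eqref{f bounds}, it is at most $C(d^n+M)|\log d|\leq CM|\log d|$. Finally, $M^2\leq Cd^{n-2}\bar v_j\bar v_k$ by Lemma \ref{lem:rep}.
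\end{proof}

The repulsion from the boundary is measured by
$$N=\sum_{j=0}^{m-1}\int_{\partial\Omega}\partial_\nu v_j\,\partial_\nu v_{m-1-j}\ud\sigma.$$
This quantity is finite because $v_j\in C^1(\overline\Omega)$, and each integrand is non-negative.

\begin{lemma}\label{lem:Hopf}
For $x\in\Omega_{t_0}$ and $0\leq j\leq m-1$, we have $\bar v_j(x)\leq Cd(x)|\partial_\nu v_j(\pi(x))|$. Moreover,
$$\int_{\Omega_{t_0}}\frac{\bar u(x)}{d(x)}f(x)\ud x\leq CN.$$
\end{lemma}
\begin{proof}
Let $d=d(x)$. For $z\in\overline{B_{d/4}(x)}$, we have
$$v_j(z)\geq\fint_{B_{3d/4}(z)}v_j\ud y\geq c\fint_{B_{d/2}(x)}v_j\ud y\geq c\bar v_j(x).$$
Compare $v_j$ with the radial harmonic function in $B_d(x)\setminus B_{d/4}(x)$ that equals $c\bar v_j(x)$ on the inner sphere and $0$ on the outer one. Both functions vanish at $\pi(x)$, and the first claim follows.

Next, let $\xi\in\partial\Omega$ with $|\xi-\pi(x)|\leq d/8$, and put $x'=\xi-d\nu(\xi)$. Then $d(x')=d$ and $|x'-x|\leq d/4$, so $\bar u(x')\geq c\fint_{B_{d/2}(x)}u\ud y\geq c\bar u(x)$. The first claim, applied at $x'$, gives $|\partial_\nu u(\xi)|\geq c\bar u(x)/d$. Let $P$ be the Poisson kernel of $\Omega$. By \eqref{classical}, the set of these $\xi$ has measure at least $c$ with respect to $P(x,\xi)\ud\sigma(\xi)$. Since $|\partial_\nu v_{m-1}(\xi)|=\int_\Omega P(x,\xi)f(x)\ud x$, we obtain
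$$N\geq\int_\Omega f(x)\int_{\partial\Omega}P(x,\xi)|\partial_\nu u(\xi)|\ud\sigma(\xi)\ud x\geq c\int_{\Omega_{t_0}}\frac{\bar u(x)}{d(x)}f(x)\ud x.\qedhere$$
\end{proof}

The last lemma adds a bubble to a given solution, at the cost of a small change in the coefficient. We use the projected bubble familiar from \cite{EGP}, \cite{DKM}, but we let the coefficient absorb the error. Write $T(K,u)=\int_\Omega Ke^{nu}\ud x$ for the total curvature.

\begin{lemma}\label{lem:bubble}
Let $K$ be Lipschitz with $a\leq K\leq b$, and let $u$ solve \eqref{equ:general}. For every sufficiently small $d>0$, there are $\phi_d\in C^1(\overline\Omega)$ and a solution $u^d$ of \eqref{equ:general} with coefficient $K^d=Ke^{-n\phi_d}$ such that, as $d\to0$,
$$\|\phi_d\|_\infty\to0,\qquad\max_\Omega u^d\to\infty,\qquad T(K^d,u^d)\to T(K,u)+2\gamma_n,$$
and, uniformly in $x,y\in\overline\Omega$,
\begin{equation}\label{phi}
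|\phi_d(x)-\phi_d(y)|\leq C_1\min\Big\{d,\frac{|x-y|}d\Big\}+o(1)|x-y|.
\end{equation}
The constant $C_1$ depends only on $\Omega,a,b$.
\end{lemma}
\begin{proof}
Take a point $p$ with $d(p)=d$, and let $B=B_{d/2}(p)$. For $0<\lambda\leq d$, set
$$U=\log\frac{d^2}{\lambda^2+|x-p|^2},\qquad g=(-\Delta)^mU=\frac{(n-1)!(2\lambda)^n}{(\lambda^2+|x-p|^2)^n},\qquad W=\cG g.$$
Here $\int_{\mr^n}g\ud x=2\gamma_n$. From \eqref{G2} and $d(y)\leq d\,(1+|y-p|/\lambda)$, we get
\begin{equation}\label{W}
0\leq W(x)\leq Cd\int_{\mr^n}\frac{\lambda^{-n}(1+|y-p|/\lambda)^{1-2n}}{|x-y|}\ud y\leq\frac{Cd}{|x-p|}.
\end{equation}
Thus the polyharmonic function $H=W-U$ satisfies $\fint_{B_d(p)}|H|\ud x\leq C$, and hence $|H|+d|\nabla H|\leq C$ in $B$.

The function $f=Ke^{nu}$ is Lipschitz, and $u=0$ on $\partial\Omega$. So for small $d$ we have $a\leq f\leq2b$ and $|\nabla\log f|\leq1/d$ in $B$. Therefore the quotient
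$$q=\frac{fe^{nW}}g=\frac{d^{2n}}{(n-1)!(2\lambda)^n}fe^{nH}$$
satisfies $c(d^2/\lambda)^n\leq q\leq C(d^2/\lambda)^n$ and $|\nabla\log q|\leq C/d$ in $B$. By the intermediate value theorem, we can fix $\lambda\in[cd^2,Cd^2]$ so that $\int_B(q-1)g\ud x=0$. Then $|\nabla q|\leq C/d$ in $B$, and
$$|q(p)-1|\leq\frac Cd\,\frac{\int_B|x-p|g\ud x}{\int_Bg\ud x}\leq\frac{C\lambda}d.$$
Define $E_1=(q-1)g$ in $B$ and $E_1=0$ elsewhere. We have shown that
\begin{equation}\label{E1}
\int E_1\ud x=0,\qquad|E_1(x)|\leq Cd\,\lambda^{-n}(1+|x-p|/\lambda)^{1-2n}.
\end{equation}

By \eqref{G2} and \eqref{E1}, $|\nabla\cG E_1|\leq Cd/\lambda\leq C/d$. To bound $\cG E_1$ itself, fix $x$ and note that $\fint_{B_r(p)}|\nabla_yG(x,y)|\ud y\leq C/r$ for $r\leq d/2$. Let $\kappa$ be the mean of $G(x,\cdot)$ over $B_\lambda(p)$. Poincar\'e's inequality on dyadic balls gives
$$\fint_{B_r(p)}|G(x,y)-\kappa|\ud y\leq C\log\frac{2r}\lambda,\qquad\lambda\leq r\leq d/2.$$
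Using \eqref{E1} on dyadic annuli, we find
$$|\cG E_1(x)|=\Big|\int_B(G(x,y)-\kappa)E_1(y)\ud y\Big|\leq Cd\sum_{i\geq0}(i+1)2^{i(1-n)}\leq Cd.$$

Now define $E_2$ in $\Omega$ by $fe^{nW}=f+g+E_1+E_2$. Then $E_2=-f$ in $B$, and $E_2=f(e^{nW}-1)-g$ outside $B$. By \eqref{W} and $\lambda\leq Cd^2$,
$$|E_2|\leq C(1+\|f\|_\infty)\min\{1,d/|x-p|\}.$$
So $E_2\to0$ in every $L^r(\Omega)$ with $r<\infty$, and $\cG E_2\to0$ in $C^1(\overline\Omega)$. Hence $\phi_d=\cG(E_1+E_2)$ tends to zero uniformly and satisfies \eqref{phi}.

Finally, put $u^d=u+W+\phi_d$. Then
$$u^d=\cG(fe^{nW}),\qquad fe^{nW}=Ke^{n(u+W)}=K^de^{nu^d},$$
so $u^d$ is a solution with coefficient $K^d$. We have $u^d(p)\geq2\log(d/\lambda)-C\to\infty$, and the total curvature equals $\int_\Omega(f+g+E_2)\ud x=T(K,u)+2\gamma_n+o(1)$.
\end{proof}

\section{Proof of Theorems}

{\bf Proof of Theorem \ref{thm:general}:}
\begin{proof}
Suppose $K$ satisfies $\mathbf{(BOC)}_{\varepsilon,\delta}$ with $\varepsilon\leq1$. Decreasing $\delta$, we may assume $\delta\leq\delta_1$. Let $0<\tau\leq\delta/12$. We first show that $N$ is bounded.

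Fix a smooth vector field $X$ on $\overline\Omega$, depending only on $\Omega$, with $X=-\nu$ on $\partial\Omega$. For $v,w\in W^{2,p}(\Omega)$, $p>n$, vanishing on $\partial\Omega$, the divergence theorem gives the Rellich identity (cf. \cite{Mi})
\begin{align*}
-\int_\Omega\big(\langle X,\nabla w\rangle\Delta v+\langle X,\nabla v\rangle\Delta w\big)\ud x
=&\int_{\partial\Omega}\partial_\nu v\,\partial_\nu w\ud\sigma\\
&+\int_\Omega\big\langle(DX+DX^{\top}-(\mathrm{div}X)\,\mathrm{Id})\nabla v,\nabla w\big\rangle\ud x.
\end{align*}
Take $v=v_j$ and $w=v_{m-1-j}$, and sum over $0\leq j\leq m-1$. The left-hand sides add up to
$$2\sum_{j=0}^{m-1}\int_\Omega v_{m-j}\langle X,\nabla v_j\rangle\ud x=2\int_\Omega f\langle X,\nabla u\rangle\ud x-\sum_{j=1}^{m-1}\int_\Omega v_jv_{m-j}\,\mathrm{div}X\ud x.$$
Since $v_jv_{m-j}\geq0$ and $\int_\Omega v_jv_{m-j}\ud x=\int_\Omega\langle\nabla u,\nabla v_{m-1}\rangle\ud x$, we obtain
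$$N\leq2\int_\Omega f\langle X,\nabla u\rangle\ud x+C\sum_{j+k=m-1}\int_\Omega|\nabla v_j||\nabla v_k|\ud x.$$
By Lemma \ref{lem:interior}, it follows that
\begin{equation}\label{Pohozaev}
N\leq2\int_{\Omega_\tau}f\langle X,\nabla u\rangle\ud x+C\sum_{j+k=m-1}\int_{\Omega_\tau}|\nabla v_j||\nabla v_k|\ud x+C_\tau.
\end{equation}

If $z\in\Omega_\tau$ and $|x-z|<d(z)/3$, then $d(x)\leq\frac43d(z)$ and $z\in B_{d(x)/2}(x)$. Thus Fubini's theorem, \eqref{energy} and Lemma \ref{lem:Hopf} give
\begin{align}
\int_{\Omega_\tau}|\nabla v_j||\nabla v_k|\ud z&\leq C\int_{\Omega_{2\tau}}\fint_{B_{d(x)/2}(x)}|\nabla v_j||\nabla v_k|\ud z\ud x\notag\\
&\leq C\int_{\Omega_{2\tau}}|\log d(x)|\,(\partial_\nu v_j\,\partial_\nu v_k)(\pi(x))\ud x\leq C\tau|\log\tau|\,N.\label{bulk}
\end{align}

For the first term in \eqref{Pohozaev}, we smooth $K$ at the scale $d(x)^2$. Take $0\leq\zeta\in C_c^\infty(B_1)$ with integral one. For $x\in\Omega_\delta$, define
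$$K^*(x)=\int d(x)^{-2n}\zeta\Big(\frac{y-x}{d(x)^2}\Big)K(y)\ud y.$$
The $x$-gradient of this kernel is supported in $B_{d(x)^2}(x)$, has integral zero, and has $L^1$ norm at most $Cd(x)^{-2}$. So $\mathbf{(BOC)}_{\varepsilon,\delta}$ implies
$$a\leq K^*\leq b,\qquad|K^*-K|\leq\varepsilon d(x),\qquad|\nabla K^*|\leq C\varepsilon/d(x).$$
Write
$$f\langle X,\nabla u\rangle=(K-K^*)e^{nu}\langle X,\nabla u\rangle+\frac1n\langle K^*X,\nabla(e^{nu}-1)\rangle$$
and integrate the last term by parts over $\Omega_\tau$. There is no contribution from $\partial\Omega$, because $e^{nu}-1=O(d(x))$. The contribution from $\{d(x)=\tau\}$ is at most $C_\tau$. Using \eqref{pointwise} and Lemma \ref{lem:Hopf}, we get
\begin{align}
\int_{\Omega_\tau}f\langle X,\nabla u\rangle\ud x&\leq C\int_{\Omega_\tau}\Big(\varepsilon d(x)|\nabla u|+\frac{\varepsilon+\tau}{d(x)}(1-e^{-nu})\Big)f\ud x+C_\tau\notag\\
&\leq C(\varepsilon+\tau)\int_{\Omega_\tau}\frac{\bar u(x)}{d(x)}f\ud x+C_\tau\leq C(\varepsilon+\tau)N+C_\tau.\label{force}
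\end{align}
Combining \eqref{Pohozaev}, \eqref{bulk} and \eqref{force}, we arrive at
$$N\leq C_2(\varepsilon+\tau|\log\tau|)N+C_\tau,\qquad C_2=C_2(\Omega,a,b)\geq1.$$
Take $\varepsilon=\varepsilon_0=1/(4C_2)$, and fix $\tau\leq\delta/12$ with $C_2\tau|\log\tau|\leq1/4$. Then $N\leq2C_\tau$.

From now on, constants may also depend on $\delta$. By \eqref{pointwise} and Lemma \ref{lem:Hopf},
$$\int_{\Omega_\tau}\frac{e^{nu}-1}{d(x)}\ud x\leq CN\leq C.$$
Hence $\int_{\Omega_t}f\ud x\leq Ct$ for $t\leq\tau$, and $\int_\Omega f\ud x\leq C$ by Lemma \ref{lem:interior}. Fix $t\leq\tau$ with $Ct\leq\gamma_n/2$. Lemma \ref{lem:Jensen} with $r=t/2$ bounds $u$ in $\Omega_{t/2}$, and Lemma \ref{lem:interior} bounds it in the rest of $\Omega$.
\end{proof}

Theorem \ref{thm:main} is the case $n=2$ of Theorem \ref{thm:higher}, so we prove them together. By concavity, every modulus satisfies
\begin{equation}\label{concave}
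\omega(t)\geq\omega(s)\min\{1,t/s\},\qquad s,t>0.
\end{equation}
In particular, $t\leq D\omega(t)/\omega(D)$ for $t\leq D$. In what follows, constants may depend on $\omega$ and $\Lambda$.

\medskip
{\bf Proof of Theorems \ref{thm:main} and \ref{thm:higher}, part (1):}
\begin{proof}
Suppose (ii) holds. Since $\omega(t^2)=o(t)$, the function $K$ satisfies $\mathbf{(BOC)}_{\varepsilon_0,\delta}$ for some $\delta$ depending only on $\Omega,a,b,\omega$. So Theorem \ref{thm:general} applies.

We reduce (i) to (ii). Put $a=\gamma_n/(4\Lambda)$, and choose $r\leq1$ with $b\,\omega(r)\leq a$. If $z\in\Omega$ and $K(z)\leq a$, then $K\leq2a$ in $\Omega\cap B_r(z)$, so $\int_{B_r(z)}f\ud y\leq\gamma_n/2$. As $\int_\Omega f\ud y\leq b\Lambda$, Lemma \ref{lem:Jensen} gives $u(z)\leq C$. Therefore
$$\phi=\cG\big((a-K)^+e^{nu}\big)\geq0$$
is bounded in $C^1(\overline\Omega)$. The function $u+\phi$ solves \eqref{equ:general} with the coefficient $\max\{K,a\}e^{-n\phi}$. This coefficient lies between two positive constants and has bounded seminorm $[\,\cdot\,]_\omega$. By case (ii), $u\leq u+\phi\leq C$.
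\end{proof}

{\bf Proof of Theorems \ref{thm:main} and \ref{thm:higher}, part (2):}
\begin{proof}
By assumption, there is $c_*>0$ such that the set $S=\{d>0:\omega(d^2)\geq c_*d\}$ contains arbitrarily small numbers. By \eqref{concave},
\begin{equation}\label{S}
\min\{d,t/d\}\leq\omega(t)/c_*\qquad\mathrm{for}\;d\in S,\;t>0.
\end{equation}

By a \emph{pair} $(K,u)$ we mean a positive Lipschitz function $K$ on $\overline\Omega$ together with a solution $u$ of \eqref{equ:general}. Pairs exist: take $u=\cG1$ and $K=e^{-nu}$. For a pair, the operator $\mathcal Lv=n\cG(Ke^{nu}v)$ is compact on $C(\overline\Omega)$. We call the pair \emph{non-degenerate} if $\mathrm{Id}-\mathcal L$ is invertible. We need two facts.
\begin{enumerate}
\item[(A)] If $(K,u)$ is a pair and $t>0$, then so is $(tKe^{n(1-t)u},tu)$, and its operator is $t\mathcal L$. The new pair is therefore non-degenerate for all $t\neq1$ close to $1$. As $t\to1$, the changes in $\log K$ and $u$ tend to zero in $C^1(\overline\Omega)$.
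\item[(B)] If $(K,u)$ is non-degenerate, the implicit function theorem gives $\sigma>0$ with the following property. Every positive continuous $K'$ with $\|\log K'-\log K\|_\infty\leq\sigma$ admits a solution $u'$ with $\|u'-u\|_\infty\leq1$ and $|T(K',u')-T(K,u)|\leq1$.
\end{enumerate}

Start from any pair. By (A), there is a non-degenerate pair $(K_0,w_0)$ arbitrarily close to it. Let $\sigma_0\leq1$ be as in (B), and as small as we wish. Put $a=e^{-1}\min K_0$, $b=e\max K_0$ and $d_0=1$. Let $i(j)=0$ for odd $j$, and $i(j)=j-2$ for even $j\geq2$.

We construct non-degenerate pairs $(K_j,w_j)$, numbers $\sigma_j\leq\sigma_{j-1}/2$ for which (B) holds, and numbers $d_j\in S$ with $d_j\leq d_{j-1}/2$, for $j\geq1$. Writing $\psi_j=\log K_j-\log K_{j-1}$ and $T_j=T(K_j,w_j)$, we require
\begin{gather}
\|\psi_j\|_\infty\leq\sigma_{j-1}/2,\qquad\max_\Omega w_j\geq j,\qquad|T_j-T_{i(j)}-2\gamma_n|\leq2,\label{ind1}\\
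|\psi_j(x)-\psi_j(y)|\leq nC_1\min\{d_j,|x-y|/d_j\}+2^{-j}|x-y|.\label{ind2}
\end{gather}
Suppose this has been done up to $j-1$. Then $\|\log K_{j-1}-\log K_i\|_\infty\leq\sigma_i$ for all $i\leq j-1$, and in particular $a\leq K_{j-1}\leq b$. By (B), the coefficient $K_{j-1}$ admits a solution whose total curvature differs from $T_{i(j)}$ by at most $1$. Apply Lemma \ref{lem:bubble} to this solution with a sufficiently small $d=d_j\in S$, and then apply (A) with $t$ sufficiently close to $1$. This gives a non-degenerate pair satisfying \eqref{ind1} and \eqref{ind2}. We then choose $\sigma_j$ by (B).

The functions $K_j$ converge uniformly to a positive function $K$, and $\|\log K-\log K_j\|_\infty\leq\sigma_j$ for all $j\geq0$. For $t>0$, the terms $\min\{d_j,t/d_j\}$ at least double as long as $d_j>\sqrt t$, and at least halve once $d_j\leq\sqrt t$. Their sum is thus at most four times the largest term, and so at most $4\omega(t)/c_*$ by \eqref{S}. Summing \eqref{ind2}, we conclude that $[\log K]_\omega<\infty$, and hence $[K]_\omega<\infty$.

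By (B), for each $j$ the fixed coefficient $K$ admits a solution $\tilde w_j$ with
$$\max_\Omega\tilde w_j\geq j-1,\qquad|T(K,\tilde w_j)-T_j|\leq1.$$
By \eqref{ind1}, $T_j\leq T_0+2\gamma_n+2$ for odd $j$, while $T_j\geq T_{j-2}+4\pi-2$ for even $j\geq2$. Since $a\leq K\leq b$, the sequences $u_k=\tilde w_{2k+1}$ and $\hat u_k=\tilde w_{2k}$ have the required properties. The approximation statement in Theorem \ref{thm:higher} follows because the initial pair and the smallness of $\sigma_0$ were at our disposal.
\end{proof}

\appendix
\section{Appendix}
Let $G_1$ and $P$ be the Green function and the Poisson kernel of $-\Delta$ in a smooth bounded domain $\Omega\subset\mr^n$, $n\geq2$. We use the classical estimates (see \cite{Wi}, \cite{CZ}, \cite{GGS})
\begin{equation}\label{classical}
G_1(x,y)\leq\frac{Cd(y)}{|x-y|^{n-1}},\qquad|\nabla_xG_1(x,y)|\leq\frac C{|x-y|^{n-1}},\qquad P(x,\xi)\geq\frac{c\,d(x)}{|x-\xi|^n}.
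\end{equation}

\begin{lemma}\label{lem:Green}
The kernel $G$ satisfies \eqref{G1} and \eqref{G2}.
\end{lemma}
\begin{proof}
The kernel $G=G_\Omega$ is the $m$-fold composition of $G_1$ with itself. So it is symmetric, non-negative, and increasing with respect to the domain. For the unit ball, $\gamma_nG_{B_1}(0,y)+\log|y|$ is radial and polyharmonic in $B_1$. It is therefore a polynomial in $|y|^2$, and is bounded. Since $n=2m$, we have $G_{B_R}(0,y)=G_{B_1}(0,y/R)$. Comparing $\Omega$ with the balls $B_{d(x)}(x)\subset\Omega\subset B_D(x)$ gives \eqref{G1}.

For $m=1$, \eqref{G2} is contained in \eqref{classical}. For $m\geq2$, we have $G_1(x,y)\leq C|x-y|^{2-n}$. By the composition formula for Riesz kernels, the $(m-1)$-fold composition of $G_1$ is at most $C|x-y|^{-2}$. Now \eqref{G2} follows from \eqref{classical} and
$$\int_{\mr^n}|x-z|^{-2}|z-y|^{1-n}\ud z=\frac{C}{|x-y|}.\qedhere$$
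\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba1} S. S. Bahoura; \textit{About Brezis--Merle problem with Lipschitz condition.} arXiv preprint.
\bibitem{Ba2} S. S. Bahoura; \textit{About Brezis--Merle problem with H\"olderian condition}, and its sequels. arXiv preprints.
\bibitem{BLS} H. Brezis, Y. Y. Li and I. Shafrir; \textit{A sup+inf inequality for some nonlinear elliptic equations involving exponential nonlinearities.} J. Funct. Anal. 115 (1993), 344--358.
\bibitem{BM} H. Brezis and F. Merle; \textit{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions.} Comm. Partial Differential Equations 16 (1991), 1223--1253.
\bibitem{CLin} C.-C. Chen and C.-S. Lin; \textit{A sharp sup+inf inequality for a nonlinear elliptic equation in $\mr^2$.} Comm. Anal. Geom. 6 (1998), 1--19.
\bibitem{CL} W. Chen and C. Li; \textit{A priori estimates for solutions to nonlinear elliptic equations.} Arch. Rational Mech. Anal. 122 (1993), 145--157.
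\bibitem{CZ} K. L. Chung and Z. Zhao; \textit{From Brownian motion to Schr\"odinger's equation.} Springer, 1995.
\bibitem{FLN} D. G. de Figueiredo, P.-L. Lions and R. D. Nussbaum; \textit{A priori estimates and existence of positive solutions of semilinear elliptic equations.} J. Math. Pures Appl. 61 (1982), 41--63.
\bibitem{DKM} M. del Pino, M. Kowalczyk and M. Musso; \textit{Singular limits in Liouville-type equations.} Calc. Var. Partial Differential Equations 24 (2005), 47--81.
\bibitem{EGP} P. Esposito, M. Grossi and A. Pistoia; \textit{On the existence of blowing-up solutions for a mean field equation.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005), 227--257.
\bibitem{GGS} F. Gazzola, H.-C. Grunau and G. Sweers; \textit{Polyharmonic boundary value problems.} Lecture Notes in Math. 1991, Springer, 2010.
\bibitem{Li} M. Li; \textit{A Liouville-type theorem in conformally invariant equations.} arXiv preprint, 2023.
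\bibitem{LW} M. Li and J. Wei; \textit{Higher order Bol's inequality and its applications.} arXiv:2308.11388.
\bibitem{LS} Y. Y. Li and I. Shafrir; \textit{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two.} Indiana Univ. Math. J. 43 (1994), 1255--1270.
\bibitem{LinWei} C.-S. Lin and J. Wei; \textit{Sharp estimates for bubbling solutions of a fourth order mean field equation.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 6 (2007), 599--630.
\bibitem{MW} L. Ma and J. Wei; \textit{Convergence for a Liouville equation.} Comment. Math. Helv. 76 (2001), 506--514.
\bibitem{MP} L. Martinazzi and M. Petrache; \textit{Asymptotics and quantization for a mean-field equation of higher order.} Comm. Partial Differential Equations 35 (2010), 443--464.
\bibitem{Mi} E. Mitidieri; \textit{A Rellich type identity and applications.} Comm. Partial Differential Equations 18 (1993), 125--151.
\bibitem{RW} F. Robert and J. Wei; \textit{Asymptotic behavior of a fourth order mean field equation with Dirichlet boundary condition.} Indiana Univ. Math. J. 57 (2008), 2039--2060.
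\bibitem{Sh} I. Shafrir; \textit{A sup+inf inequality for the equation $-\Delta u=Ve^u$.} C. R. Acad. Sci. Paris S\'er. I Math. 315 (1992), 159--164.
\bibitem{Wei} J. Wei; \textit{Asymptotic behavior of a nonlinear fourth order eigenvalue problem.} Comm. Partial Differential Equations 21 (1996), 1451--1467.
\bibitem{Wi} K.-O. Widman; \textit{Inequalities for the Green function and boundary continuity of the gradient of solutions of elliptic differential equations.} Math. Scand. 21 (1967), 17--37.
\bibitem{Xu} X. Xu; \textit{Uniqueness and non-existence theorems for conformally invariant equations.} J. Funct. Anal. 222 (2005), 1--28.
\end{thebibliography}
\end{document}
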